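\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\bC}{\mathbf C}
\newcommand{\bL}{\mathbf L}
\newcommand{\cK}{\mathcal K}
\newcommand{\sing}{\operatorname{sing}}

\title{Smoothness of singular sets:\\ stationary varifolds with cylindrical singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In every dimension and codimension, we prove a weighted estimate for the Jacobi operator of a cylinder $\cC\times\R^k$ over a regular minimal cone, modulo motions of its axis. We draw two consequences for a stationary integral varifold which is close to such a cylinder and whose singular set has no gaps. 1. The singular set is a $C^\infty$ submanifold, and the tangent cones along it are unique. No integrability or stability of $\cC$ is needed. 2. If the link of $\cC$ is integrable, the singular set is real analytic. Simon had obtained $C^{1,\alpha}$ regularity under an integrability hypothesis.
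\end{abstract}
\tableofcontents

\section{Introduction}

The simplest non-isolated singularity of a minimal submanifold is a cylinder
\[
\bC=\cC\times\R^k\subset\R^\ell\times\R^k ,
\]
where $\cC$ is a minimal cone that is singular only at its vertex. Such cylinders are the tangent cones along the top singular stratum of an area-minimizing hypersurface. Simon \cite{S93} studied minimal submanifolds close to $\bC$, assuming an integrability condition on Jacobi fields. He showed that if the points of maximal density leave no gaps along the axis, then they form a $C^{1,\alpha}$ submanifold. Much later he showed that, for smooth ambient metrics, the singular set can be an arbitrary closed subset of the axis \cite{S23}. As Mazzeo and Parker \cite{MP} point out, the regularity of the singular set for Euclidean or analytic metrics has remained open. We address the gap-free case of this problem.

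\textit{If the singular set has no gaps, is it smooth, or even analytic? Does the answer depend on the cone?}

Smoothness turns out to hold for every regular cone.

\begin{thm}\label{simple}
Let $V$ be a stationary integral varifold which is weakly close to the multiplicity one cylinder $\cC\times\R^k$. Suppose that every slice $\R^\ell\times\{y\}$ contains a point at which the density of $V$ is almost that of $\cC$. Then, in the interior, $\sing V$ is a $k$-dimensional $C^\infty$ submanifold, and $V$ has a unique tangent cone at each of its points. If the link of $\cC$ is integrable, then $\sing V$ is real analytic.
\end{thm}

\begin{rmk}
The precise statement is \textbf{Theorem \ref{main}}, and that is the one we prove. It improves the gap-free case of \cite{S93} in two ways. The conclusion $C^{1,\alpha}$ becomes $C^\infty$, or analytic. For the $C^\infty$ conclusion, the hypothesis on Jacobi fields is removed.
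\end{rmk}

\begin{rmk}
Convergence to a non-integrable cone can be logarithmic \cite{AS}. Thus the smoothness of the singular set is not a consequence of a power decay of $V$ to its tangent cones. The links $S^p\times S^q$ of the quadratic cones are integrable, so the analytic conclusion covers the Simons cone for every $k$.
\end{rmk}

\begin{rmk}
Some hypothesis on gaps is necessary: Sz\'ekelyhidi \cite{Sz2} constructed isolated singularities with cylindrical tangent cones. We do not describe singular sets with gaps, and we do not claim analyticity for non-integrable links.
\end{rmk}

The method comes from Wang's work \cite{W} on $G_2$-instantons with point singularities. There one separates variables using the spectrum of an operator on the link, and chooses a weight that avoids this spectrum. The true operator is treated as a small scale-invariant perturbation of the model, and the nonlinearity is handled in a hybrid space with good multiplicative properties. We follow this scheme along a singular axis, with the position of the axis as an additional unknown.

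In general the model operator now has no right inverse, because it has infinitely many obstructions. The point is that \textbf{regularity needs only a lower bound for the operator, and obstructions do not affect a lower bound}. Our main linear result is as follows (see Section \ref{defs} for the notation).

\begin{thm}\label{linear}
Let $\nu$ be a generic weight. Then every pair $u$ on $\HH$ with $\|u\|_\nu<\infty$ satisfies $\|u\|_\nu\le C_\nu\|\bL u\|_{0,\nu}$.
\end{thm}

We apply this to the difference between $V$ and its translates along the axis. With a small negative weight, it shows that \textbf{each derivative along the axis costs only a factor $r^{-\delta}$}, where $r$ is the distance to the axis. This loss is integrable in $r$, so it does not affect the position of the singular set.

For minimizing hypersurfaces, no hypothesis on densities or cones has to be checked.

\begin{cor}\label{hyp}
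Let $M^n$, $n\ge8$, be an area-minimizing boundary in an open subset of $\R^{n+1}$. Let $\mathcal G\subset\sing M$ be an $(n-7)$-dimensional Lipschitz graph. Then $\mathcal G$ has a dense, relatively open subset near which $\sing M$ equals $\mathcal G$ and is a $C^\infty$ submanifold.
\end{cor}

The closest earlier work is \cite{S93}. Colombo, Edelen and Spolaor \cite{CES} extended its $C^{1,\alpha}$ theorem to polyhedral cones. Rectifiability of singular sets is due to Simon \cite{S95} and Naber--Valtorta \cite{NV}, and uniqueness of certain cylindrical tangent cones to Simon \cite{S94} and Sz\'ekelyhidi \cite{Sz1}. For smooth sheets meeting along a common boundary, higher regularity was proved by Kinderlehrer--Nirenberg--Spruck \cite{KNS} and Krummel \cite{Kr}. Mazzeo and Parker \cite{MP} construct non-product minimal submanifolds with cylindrical tangent cones. The preprint \cite{SL} concerns exact special Lagrangians near stable cylindrical cones, and \cite{SWX} concerns mean curvature flow.

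Weighted theory on cones and edges goes back to \cite{CHS,LM,Ma}. We also borrow Simon's proof of estimates by scaling \cite{S97}, his \L ojasiewicz inequality \cite{S83}, and Angenent's device of inserting a parameter \cite{An}. The loss of a little weight per derivative is familiar from center manifold theory \cite{VG}.

The main implications are the following.
\[
\begin{array}{ccccccc}
\text{Lemma \ref{ode}}&\to&\text{Theorem \ref{linear}}&\to&\text{Lemma \ref{decay}}&\to&\text{Proposition \ref{persist}}\\
&&\downarrow&&&&\downarrow\\
&&\text{Propositions \ref{tang}, \ref{hybrid}}&&\longrightarrow&&\text{Theorem \ref{main}}
\end{array}
\]

Section \ref{defs} fixes the notation. Section \ref{local} contains the theory on the model cylinder. In Section \ref{global} we show that $V$ stays close to that cylinder at all scales. Section \ref{regularity} proves the geometric statements. Two auxiliary lemmas are in the Appendix.

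\section{Definitions and Setting}\label{defs}

Fix $m\ge2$, $k\ge1$ and $\ell>m$. We write $z=(x,y)\in\R^\ell\times\R^k$ and $Q_R=B_R^\ell\times B_R^k$.

\begin{Def}
A \textbf{regular cone} is a cone $\cC\subset\R^\ell$, other than a plane, whose link $\Sigma^{m-1}\subset S^{\ell-1}$ is a closed embedded minimal submanifold. The link may be disconnected. The density of $\cC$ at the vertex is $\Theta_\cC>1$. The link is \textbf{integrable} if the nearby minimal submanifolds of the sphere form a manifold whose tangent space at $\Sigma$ is the space of all Jacobi fields of $\Sigma$.
\end{Def}

We identify $\bC=\cC\times\R^k$ with its multiplicity one varifold. Let $d$ be a metric for the weak convergence of $(m+k)$-varifolds in $Q_5$. Let $V_{z,\rho}$ be the image of $V$ under $z'\mapsto(z'-z)/\rho$.

\begin{Def}
$V$ satisfies \textbf{Condition $(H_\epsilon)$} if it is a stationary integral varifold in $Q_5$, $d(V,\bC)\le\epsilon$, and the compact set
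\[
S=\{z\in\overline Q_3:\ \Theta(V,z)\ge\Theta_\cC-\epsilon\}
\]
projects onto $\overline B{}^k_3$. For $z\in S$ and $\rho\le1/10$, we call $(z,\rho)$ \textbf{$\eta$-good} if $d(V_{z,\rho},\bC)\le\eta$.
\end{Def}

We use the monotonicity formula, Allard's compactness and regularity theorems, and the stratification of the singular set; see \cite{Al,S83b,S93}. We also use the \L ojasiewicz--Simon inequality \cite{S83,S96}. It provides $\vartheta\in(0,\frac12]$ such that every normal graph $\Sigma'\subset S^{\ell-1}$ over $\Sigma$ of small $C^3$ norm satisfies
\begin{equation}\label{LS}
\big||\Sigma'|-|\Sigma|\big|^{1-\vartheta}\le C\|\vec H_{\Sigma'}\|_{L^2}.
\end{equation}
Here $|\cdot|$ is volume, and the mean curvature is taken in the sphere. If $\Sigma$ is integrable, one may take $\vartheta=\frac12$.

\begin{Def}
Let $\HH=\{(r,y):r>0,\ y\in\R^k\}$. On $\HH$ put $\nabla=(\partial_r,\partial_y)$ and
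\[
\Delta=\partial_r^2+\frac{m-1}r\partial_r+\Delta_y .
\]
At the point $(r\theta,y)$, $\theta\in\Sigma$, the Jacobi operator of $\bC$ is $\Delta-r^{-2}J$. Here $J$ is a self-adjoint Laplace type operator on the normal bundle of $\Sigma$ in the sphere. Let $\Gamma$ be the discrete set of real parts of the solutions of
\[
\gamma(\gamma+m-2)=\lambda,\qquad\lambda\in\operatorname{spec}J.
\]
A weight $\nu$ is \textbf{generic} if $0<|\nu|<1$ and $1+\nu\notin\Gamma$.
\end{Def}

For $e\in\R^\ell$, let $e^\perp$ be its component normal to $\cC$. The space $\mathcal T$ of these fields lies in $\ker J$. The map $e\mapsto e^\perp$ is injective, since a regular cone is not invariant under any translation.

\begin{Def}
A \textbf{pair} $u=(a,w)$ consists of a map $a(r,y)\in\R^\ell$ and a normal field $w(r,y,\theta)$ of $\Sigma$, with $w(r,y,\cdot)$ orthogonal to $\mathcal T$ in $L^2(\Sigma)$. We write $Z=(\nabla a,w)$.

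For $P=(r_P,y_P)\in\HH$, the \textbf{box} at $P$ is $\{|(r,y)-P|\le r_P/2\}\times\Sigma$. Let $|f|_{j,P}$ be the $C^{j,1/2}$ norm of $f$ on this box after dilating $(r,y)$ by $1/r_P$. Put
\[
\|f\|_{j,\nu}=\sup_Pr_P^{-\nu}|f|_{j,P},\qquad
\|u\|_\nu=\|\nabla a\|_{1,\nu}+\|w\|_{2,\nu}.
\]
For objects defined on $D=(0,4)\times B_4^k$, the supremum is over $P\in(0,2]\times\overline B{}_2^k$. If the support lies in $\cK=(0,1]\times\overline B{}_1^k$, this is also the supremum over $\HH$.
\end{Def}

Constants $C,c>0$ depend on $\cC$, $k$, the weights and the number of derivatives. We write $\omega(\eta)$ for a quantity that tends to $0$ with $\eta$, with the same dependence.

\section{Local theory}\label{local}

\subsection{Separation of variables on the model cylinder}

Fix $\chi\in C_c^\infty((-1,1)\times B_1^k)$ with $\chi=1$ on $[-\frac12,\frac12]\times B^k_{1/2}$. For a pair $u$ and a small $p\in\R^k$, consider
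\begin{equation}\label{Xi}
\Xi_{u,p}(r,y,\theta)=\big(a(r,y)+r\theta+rw(r,y,\theta),\ y+\chi(r,y)p\big).
\end{equation}
Let $F(u,p)$ be $r$ times the mean curvature vector of $\Xi_{u,p}$, projected to the normal space of $\cC$ at $\theta$. When $\|u\|_0+|p|$ is small, $\Xi_{u,p}$ is an immersion, and it is minimal exactly when $F(u,p)=0$.

Differentiating (\ref{Xi}) shows that $F$ is an analytic function, with coefficients depending smoothly on $\theta$, of
\begin{equation}\label{jets}
\nabla a,\quad r\nabla^2a,\quad \partial^iw\ \ (i\le2),\quad p\nabla\chi,\quad rp\nabla^2\chi .
\end{equation}
Here $\partial$ stands for any of $r\partial_r$, $r\partial_y$, $\nabla_\theta$.

The normal part of the variation of $\Xi$ at $(0,0)$ is $a^\perp+rw$. Since $Ja^\perp=0$, the linearization $\bL=D_uF(0,0)$ is
\begin{equation}\label{L}
\bL u=(r\Delta a)^\perp+\big[(r\partial_r)^2+m\,r\partial_r+(m-1)+r^2\Delta_y-J\big]w .
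\end{equation}
The first term lies in $\mathcal T$ and the second is orthogonal to $\mathcal T$. Thus $\bL u=f$ splits into an elliptic equation for $a$ and one for $w$.

Put $T_p(r,y)=(r,y+\chi p)$ and $u^p=u\circ T_p$. Then $\Xi_{u^p,p}=\Xi_{u,0}\circ T_p$. For small $p$ this gives
\begin{equation}\label{shift}
F(u^p,p)=F(u,0)\circ T_p,\qquad \|u^p\|_0\le C\|u\|_0,\qquad \operatorname{supp}(u^p-u)\subset\cK .
\end{equation}

\subsection{The equations for the Fourier coefficients}

\begin{lem}\label{ode}
Let $\lambda\in\R$, and let $\beta>0$ differ from the real parts of the roots $\gamma_\pm$ of $\gamma(\gamma+m-2)=\lambda$. If $\Delta f=\lambda r^{-2}f$ and $|f|\le Cr^\beta$ on $\HH$, then $f=0$.
\end{lem}

\begin{proof}
Order the roots so that $\operatorname{Re}\gamma_-\le\operatorname{Re}\gamma_+$. Then $\operatorname{Re}\gamma_-\le0$.

\emph{Case 1: $\beta<\operatorname{Re}\gamma_+$.} Then $\beta(\beta+m-2)<\lambda$. If $f\ne0$, we may assume $K=\sup r^{-\beta}f>0$. Translate and dilate a maximizing sequence of points to $(1,0)$. In the limit we obtain a solution $f_\infty\le Kr^\beta$ with equality at $(1,0)$. At that point $(\Delta-\lambda r^{-2})(Kr^\beta-f_\infty)\ge0$. But this quantity equals $K(\beta(\beta+m-2)-\lambda)<0$.

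\emph{Case 2: $\beta>\operatorname{Re}\gamma_+$.} Convolving in $y$ with an approximate identity whose Fourier transform has compact support, we may assume that $f(r,\cdot)$ has spectrum in a fixed ball. On bounded functions with spectrum in that ball, $\Delta_y$ is bounded in the supremum norm. With $t=\log r$, we have an ODE in this Banach space:
\[
\ddot f+(m-2)\dot f-\lambda f=-e^{2t}\Delta_yf .
\]
Interior estimates give $\|f\|+\|\dot f\|\le Ce^{\beta t}$. The fundamental solution of the left side grows at most like $e^{\beta't}$ for some $\beta'<\beta$. Variation of constants from $t=-\infty$ therefore has no boundary term, and gives
\[
\|f(t)\|\le C\int_{-\infty}^te^{\beta'(t-t')}e^{2t'}\|f(t')\|\,dt'.
\]
So $b(t)=\sup_{t'\le t}e^{-\beta t'}\|f(t')\|$ satisfies $b(t)\le Ce^{2t}b(t)$. Hence $f$ vanishes for very negative $t$, and then for all $t$ by uniqueness for ODEs.
\end{proof}

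\subsection{A priori estimates}

\begin{proof}[\textbf{Proof of Theorem \ref{linear}}]
We first show that $\bL u=0$ and $\|u\|_\nu<\infty$ imply $Z=0$. Each Fourier coefficient of $rw$ with respect to $J$ satisfies Lemma \ref{ode} with $\beta=1+\nu$. So $w=0$.

The function $a(|x'|,y)$ is harmonic on $(\R^m\setminus0)\times\R^k$, with $|\nabla a|\le C|x'|^\nu$. Since $\nu>-1$, it is locally bounded near the axis. Since $m\ge2$, it extends to an entire harmonic function. If $\nu<0$, the averages of its gradient over large balls tend to $0$. If $0<\nu<1$, its gradient grows sublinearly and vanishes on the axis. In both cases $\nabla a=0$.

Next, interior Schauder estimates for (\ref{L}) give
\[
\|u\|_\nu\le C\big(\|\bL u\|_{0,\nu}+\sup r^{-\nu}|Z|\big).
\]
Suppose $\|u_i\|_\nu=1$ and $\|\bL u_i\|_{0,\nu}\to0$. Then $r^{-\nu}|Z_i|\ge c$ somewhere over a point $P_i$. Translations in $y$ and the dilations
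\[
(a,w)\mapsto\rho^{-\nu}\big(\rho^{-1}a(\rho\,\cdot),w(\rho\,\cdot)\big)
\]
preserve both norms. We may therefore assume $P_i=(1,0)$ and $a_i(1,0)=0$. A subsequence converges in $C^2_{loc}$ to a pair with $\bL u=0$, $\|u\|_\nu<\infty$ and $Z\ne0$. This contradicts the first part.
\end{proof}

\begin{cor}\label{pert}
Let $\nu<0$ be generic. There is $\eta_\nu>0$ such that the following hold for pairs on $D$ with $\|u\|_0,\|u'\|_0,|p|\le\eta_\nu$.
\begin{enumerate}
\item If $\xi$ is supported in $\cK$ and $\|\xi\|_\nu<\infty$, then $\|\xi\|_\nu\le C\|D_uF(u,p)\xi\|_{0,\nu}$.
\item If $u-u'$ is supported in $\cK$, then $\|u-u'\|_\nu\le C\|F(u,p)-F(u',p)\|_{0,\nu}$.
\end{enumerate}
\end{cor}

\begin{proof}
By (\ref{jets}), $\|(D_uF(u,p)-\bL)\xi\|_{0,\nu}\le C\eta_\nu\|\xi\|_\nu$. The same holds for the average of $D_uF$ along the segment from $u'$ to $u$. This term can be absorbed in Theorem \ref{linear}. In the second statement, $\|u-u'\|_\nu$ is finite because $\nu<0$.
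\end{proof}

\begin{prop}\label{tang}
For each $j\ge1$ there is $\eta>0$ with the following property. Let $u$ be a smooth pair on $D$ with $F(u,0)=0$ and $\|u\|_0\le\eta$. Then $g(y)=\lim_{r\to0}a(r,y)$ is $C^j$ near $y=0$.
\end{prop}

\begin{proof}
Choose $\delta>0$ so that $-\delta,-2\delta,\dots,-j\delta$ are generic. Take $\eta$ and $|p|$ so small that Corollary \ref{pert} applies to $u^p$ for all these weights. For $r>0$, $u^p$ is smooth in $p$, and its $p$-derivatives are supported in $\cK$. We claim that
\begin{equation}\label{pder}
\|\partial_p^\beta u^p\|_{-|\beta|\delta}\le C,\qquad1\le|\beta|\le j .
\end{equation}

By (\ref{shift}), $F(u^p,p)=0$ for all small $p$. Hence
\[
F(u^p,p)-F(u^q,p)=F(u^q,q)-F(u^q,p).
\]
The right side has $\|\cdot\|_{0,0}$ norm at most $C|p-q|$. Corollary \ref{pert} gives $\|u^p-u^q\|_{-\delta}\le C|p-q|$. Letting $q\to p$ proves (\ref{pder}) for $|\beta|=1$.

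Assume (\ref{pder}) up to order $l<j$. Let $|\beta|=l$, $\xi^p=\partial_p^\beta u^p$ and $\Lambda_p=D_uF(u^p,p)$. Differentiating the equation gives $\Lambda_p\xi^p=R(p)$. Each term of $R(p)$ is a derivative of $F$ at $(u^p,p)$, applied to $p$-derivatives of $u^p$ of orders less than $l$ and of total order at most $l$.

Weights add under multiplication. So the induction hypothesis bounds $\partial_pR$ in weight $-(l+1)\delta$. It also bounds the coefficients of $\partial_p\Lambda_p$ in weight $-\delta$. Consequently
\[
\Lambda_p(\xi^p-\xi^q)=R(p)-R(q)-(\Lambda_p-\Lambda_q)\xi^q
\]
has $\|\cdot\|_{0,-(l+1)\delta}$ norm at most $C|p-q|$. The difference $\xi^p-\xi^q$ has finite norm in weight $-l\delta$, and hence in weight $-(l+1)\delta$. Corollary \ref{pert} now gives (\ref{pder}) at order $l+1$.

Where $\chi=1$, derivatives in $p$ are derivatives in $y$. Thus $|\partial_r\partial_y^\beta a|\le Cr^{-j\delta}$ near $(0,0)$ for $|\beta|\le j$. Since $j\delta<1$, $a(r,\cdot)$ converges in $C^j$ as $r\to0$.
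\end{proof}

\subsection{Hybrid spaces}

Spaces with negative weight are not closed under multiplication. For analyticity we combine a bound on $Z$ with decay of its derivatives.

\begin{Def}
Fix $\mu\in(0,1)$ with $\mu,1+\mu\notin\Gamma$. The spaces $X$ of pairs and $Y$ of normal fields on $D$ are defined by
\begin{gather*}
\|u\|_X=\|u\|_0+[u],\qquad [u]=\|r\nabla^2a\|_{1,\mu}+\|r\nabla w\|_{2,\mu},\\
\|f\|_Y=\|f\|_{0,0}+\|r\nabla f\|_{0,\mu}.
\end{gather*}
In $X$, $a$ is taken modulo constants. Let $X_0$ be the Banach space of pairs of finite norm that are supported in $\cK$.
\end{Def}

The product rule gives $\|ff'\|_Y\le C\|f\|_Y\|f'\|_Y$. The quantities (\ref{jets}) are bounded linear functions of $(u,p)\in X\times\R^k$ in the $Y$ norm. Hence $F:X\times\R^k\to Y$ is analytic near the origin. Also $\|u^p\|_X\le C\|u\|_X$ for small $p$.

\begin{prop}\label{hybrid}
Every $u\in X_0$ satisfies $\|u\|_X\le C\|\bL u\|_Y$.
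\end{prop}

\begin{proof}
Write $\bL u=f=f_a^\perp+f_w$ as in (\ref{L}), with $f_a=r\Delta a$. The operator $\bL$ commutes with $\partial_y$. Theorem \ref{linear} with $\nu=\mu-1$ therefore gives
\begin{equation}\label{ypart}
\|r\partial_y\nabla a\|_{1,\mu}+\|r\partial_yw\|_{2,\mu}\le C\|f\|_Y .
\end{equation}
Next, $\bL(0,r\partial_rw)=r\partial_rf_w-2r^2\Delta_yw$. By (\ref{ypart}) and Theorem \ref{linear} with $\nu=\mu$, we get $\|r\partial_rw\|_{2,\mu}\le C\|f\|_Y$.

It remains to estimate $\psi=ra_{rr}$. It solves
\[
(r\partial_r+m-1)\psi=h,\qquad h=r\partial_r(f_a-r\Delta_ya),
\]
and $\|h\|_{0,\mu}\le C\|f\|_Y$ by (\ref{ypart}). As $\psi$ is bounded,
\[
\psi(r,y)=\int_0^1t^{m-2}h(tr,y)\,dt .
\]
Thus $|\psi|\le Cr^\mu\|f\|_Y$. The equation then controls $r\partial_r\psi$, and (\ref{ypart}) controls $r\partial_y\psi$. Hence $\|\psi\|_{1,\mu}\le C\|f\|_Y$.

We have bounded $[u]$. Finally, $u$ vanishes for $r>1$ and $r^{\mu-1}$ is integrable. Integration in $r$ gives $\|u\|_0\le C[u]$.
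\end{proof}

\section{Global theory}\label{global}

Throughout this section $V$ satisfies $(H_\epsilon)$. The number $\eta$ is small, and $\epsilon$ is small compared with $\eta$.

\subsection{Coordinates around the singular set}

Suppose $(z,\rho)$ is $\eta$-good. By Allard's theorem, $V_{z,\rho}$ is a multiplicity one normal graph over $\bC$ in the region $\{\omega(\eta)\le|x|\le4,\ |y|\le4\}$. Away from the axis, each of its $C^j$ norms is $\omega(\eta)$.

\begin{lem}\label{coord}
Let $z_0=(x_0,y_0)\in S$. Suppose $(z_0,\rho')$ is $\eta$-good for all $\rho'\in[\rho,1/10]$.
\begin{enumerate}
\item If $(x,y)\in S$ and $|y-y_0|\le\rho$, then $|x-x_0|\le\omega(\eta)\rho$.
\item On the box at $P=(\rho,y_0)$ there is a unique small pair $u$, with $a$ near $x_0$, such that $\Xi_{u,0}$ parametrizes a part of the support of $V$. It satisfies $F(u,0)=0$, $|a-x_0|\le\omega(\eta)\rho$, and $|Z|_{j,P}\le\omega(\eta)$ for each $j$.
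\end{enumerate}
\end{lem}

\begin{proof}
Points of $S$ have density greater than $1$, so they avoid graphical regions. Hence $S$ is within $\omega(\epsilon)$ of the axis. Moreover, if $z=(x,y)\in S$ and $|z-z_0|\le3\rho'$ at a good scale $\rho'$, then $|x-x_0|\le\omega(\eta)\rho'$. Applying this as $\rho'$ decreases from $1/10$ to $\rho$ proves the first statement.

For the second, fix $(r,y)$ in the box and take $a$ with $|a-x_0|\le c\rho$. The slice of $V$ at height $y$, translated by $-a$, is a normal graph over $\cC$ near radius $r$. Let $v_a(\theta)$ be the value of the graph function at $r\theta$. The derivative of $a\mapsto v_a$ is close to $e\mapsto-e^\perp$. By the implicit function theorem there is exactly one such $a$ with $v_a\perp\mathcal T$. Put $w=v_a/r$. The bounds follow from those for the graph.
\end{proof}

By uniqueness and the first statement, these pairs agree on overlapping boxes. The construction depends smoothly on the graph and commutes with translations and dilations. For a cylinder close to $\bC$ it therefore gives a $Z$ which is independent of $(r,y)$, and $\partial_ya$ is the slope of the axis of that cylinder.

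\begin{lem}\label{limit}
Let $V_i$ satisfy $(H_{\epsilon_i})$ with $\epsilon_i\to0$. Let $z_i=(x_i,y_i)\in S_i$ with $|y_i|\le5/2$. Suppose $(z_i,\rho')$ is $\eta$-good for all $\rho'\in[\rho_i,1/10]$. Then a subsequence of $(V_i)_{z_i,\rho_i}$ converges to a multiplicity one cylinder of density $\Theta_\cC$. Its axis is a $k$-plane close to $\R^k$, and its cross-section is a regular cone close to $\cC$.
\end{lem}

\begin{proof}
If $\rho_i\not\to0$, we may take the limit to be $\bC$. Suppose $\rho_i\to0$. The density ratios of $V_i$ at $z_i$, on scales at most $1$, lie between $\Theta_\cC-\epsilon_i$ and $\Theta_\cC+o(1)$. So the limit is a stationary cone of density $\Theta_\cC$.

Limits of the rescaled points of $S_i$ have density at least $\Theta_\cC$. Hence they lie in the linear subspace along which the cone is invariant. By $(H_{\epsilon_i})$ and Lemma \ref{coord}, this subspace projects onto $\R^k$. It avoids the graphical region, so it is a $k$-plane close to $\R^k$. The link of the cross-section lies in the graphical region, which gives the remaining assertions.
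\end{proof}

\subsection{Decay of the variation along the axis}

The next estimate uses information only down to a scale $s\ge0$.

\begin{lem}\label{decay}
There is $\kappa>0$ with the following property. Let $u$ be a pair, defined on the part $r\ge s$ of $D$, with $F(u,0)=0$ and with the bounds on $Z$ from Lemma \ref{coord}. Then
\[
|r\partial_yZ|_{4,(\rho,0)}\le C\big(\rho^\kappa+(s/\rho)^\kappa\big),\qquad6s\le\rho\le1/4 .
\]
\end{lem}

\begin{proof}
Fix a generic weight $-\delta<0$. If $s=0$, put $\tilde u=u$. Otherwise put $\tilde u(r,y)=u(s\phi(r/s),y)$. Here $\phi\ge2$ is a fixed smooth function with $\phi(t)=2$ for $t\le1$ and $\phi(t)=t$ for $t\ge3$.

Then $\|\tilde u\|_0\le\omega(\eta)$. Also $F(\tilde u,0)$ is bounded in $\|\cdot\|_{0,0}$ and vanishes for $r\ge3s$. By (\ref{shift}),
\[
\|F(\tilde u^p,p)\|_{0,-\delta}\le Cs^\delta,\qquad
\|F(\tilde u,p)\|_{0,-\delta}\le C(s^\delta+|p|).
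\]
Corollary \ref{pert} gives $\|\tilde u^p-\tilde u\|_{-\delta}\le C(s^\delta+|p|)$. On the box at $(\rho,0)$ we have $\chi=1$ and $\tilde u=u$. So, for $|p|\le c\rho$,
\[
|Z(r,y+p)-Z(r,y)|\le C\big(\rho^{1-\delta}+(s/\rho)^\delta\big).
\]
Interpolation with the bounds on the higher derivatives of $Z$ proves the lemma.
\end{proof}

\subsection{Closeness to the cylinder at all scales}

\begin{prop}\label{persist}
For every $\eta>0$ there is $\epsilon>0$ such that, under $(H_\epsilon)$, the pair $(z,\rho)$ is $\eta$-good whenever $z=(x,y)\in S$, $|y|\le2$ and $0<\rho\le1/10$.
\end{prop}

\begin{proof}
We may assume $\eta$ is small. Suppose the statement fails for a sequence with $\epsilon\to0$; we omit the index. Let $s$ be the largest $\rho\le1/10$ for which some $z\in S$ satisfies
\[
|y|\le2+\sqrt\rho,\qquad d(V_{z,\rho},\bC)\ge\eta .
\]
Let $z_0=(x_0,y_0)$ be such a point for $\rho=s$. Then $s\to0$ and $d(V_{z_0,s},\bC)=\eta$. All pairs $(z,\rho)$ with $\rho\ge s$ and $|y|\le2+\sqrt\rho$ are $\eta$-good.

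\emph{Step 1: the variation along the axis is summable over scales.} Let $24s\le\rho\le c$. Put
\[
s'=\max(4s,\rho^{3/2}),\qquad R=\sqrt{s'}/8 .
\]
Since $|y_0|+4R\le2+\sqrt{s'}$, the pair $u$ of Lemma \ref{coord} is defined for $s'\le r\le4R$ and $|y-y_0|\le4R$. Also $6s'\le\rho\le R/4$ if $c$ is small. Dilating by $1/R$ and applying Lemma \ref{decay}, we obtain, with a smaller $\kappa$,
\begin{equation}\label{ydecay}
|r\partial_yZ|_{4,(\rho,y_0)}\le C\big((\rho/R)^\kappa+(s'/\rho)^\kappa\big)\le C\big(\rho^{\kappa/4}+(s/\rho)^{\kappa/4}\big).
\end{equation}
By Lemma \ref{limit}, the left side also tends to $0$ along the sequence, uniformly in $\rho$.

Take the geometric mean of these two bounds and rename $\kappa$. With $t=\log\rho$, $t_0=\log(24s)$ and $t_1=\log c$, this gives
\begin{equation}\label{tau}
|r\partial_yZ|_{4,(\rho,y_0)}\le\tau(t):=\sigma\big(e^{\kappa(t-t_1)}+e^{\kappa(t_0-t)}\big),\qquad0<\sigma\to0 .
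\end{equation}

\emph{Step 2: one plane is almost tangent at all these scales.} Let $t_*$ be the midpoint of $[t_0,t_1]$, and put $A=\partial_ya(e^{t_*},y_0)$. The derivative $r\partial_r\partial_ya$ is a component of $r\partial_yZ$. Integrating (\ref{tau}) from $t_*$ gives
\[
|\partial_ya-A|_{4,(\rho,y_0)}\le C\tau(t).
\]
At the fixed scale $c$ we have $\partial_ya\to0$. Hence $A\to0$, and $\partial_ya\to0$ uniformly on all these boxes.

Let $T$ be the graph of $A$. For a unit vector $e\in\R^k$, the vector $(\partial_ea+r\partial_ew,\,e)$ is tangent to $V$. So the normal component of the constant vector $(Ae,e)$ is $O(\tau)$, together with three scale-invariant derivatives.

Let $N$ be the slice of the support of $V$ by $z_0+T^\perp$. Identify this plane with $\R^\ell$ by a translation and a rotation that tends to the identity. On the annuli under consideration, $N$ is a graph over $\cC$ of size $\omega(\eta)$.

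Write $V$ locally as a graph, with $T$ among the independent directions. In the minimal surface system, all terms containing a derivative along $T$ are $O(\tau/\rho)$. Omitting them leaves the minimal surface system for $N$. Thus $|x|\vec H_N=O(\tau)$, together with two scale-invariant derivatives.

\emph{Step 3: the cross-section does not drift.} Apply Lemma \ref{slice} to $N$, and use its notation. Take any sequence of scales in $[24s,c]$. By Lemma \ref{limit} and Step 2, $V$ subconverges at these scales to a cylinder of density $\Theta_\cC$ with axis $\R^k$. Hence $\sup_t|E(t)-|\Sigma||\to0$. Lemma \ref{slice} gives
\[
\|h(t_0+1)-h(t_1-1)\|_{L^2(\Sigma)}\to0 .
\]
Since $V\to\bC$, we have $h(t_1-1)\to0$. So $h(t_0+1)\to0$ as well.

The scale $e^{t_0+1}$ is a fixed multiple of $s$. Therefore the cylinder obtained as the limit of $V_{z_0,s}$ has axis $\R^k$ and cross-section $\cC$. This contradicts $d(V_{z_0,s},\bC)=\eta$.
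\end{proof}

\section{Regularity of the singular set}\label{regularity}

We can now state the precise form of Theorem \ref{simple}.

\begin{thm}\label{main}
Let $\cC$ be a regular cone of dimension $m\ge2$, and let $k\ge1$. There is $\epsilon=\epsilon(\cC,k)>0$ such that every $V$ satisfying $(H_\epsilon)$ has the following properties.
\begin{enumerate}
\item $\sing V\cap Q_1$ is the graph of a function $g:B_1^k\to\R^\ell$. At each of its points $z$, the varifold $V$ has density $\Theta_\cC$ and a unique tangent cone. This cone is a multiplicity one cylinder $\cC_z\times T_z$, with $\cC_z$ a regular cone and $T_z$ a $k$-plane.
\item The function $g$ is $C^\infty$.
\item If the link of $\cC$ is integrable, then $g$ is real analytic.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Part 1.} Fix a small $\eta$ and apply Proposition \ref{persist}. By Lemma \ref{coord}, the part of $S$ over $\overline B{}_2^k$ is the graph of a function $g$ with local Lipschitz constant $\omega(\eta)$. Moreover $g(y)=\lim_{r\to0}a(r,y)$.

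Points of this graph have density greater than $1$, so they are singular. Any other point $(x,y)\in Q_1$ of the support lies in a graphical region. If $\rho=|x-g(y)|\le1/10$, it is the region of the good pair $((g(y),y),\rho)$. Otherwise it is the region given by the closeness of $V$ to $\bC$. So that point is regular.

The derivation of (\ref{ydecay}) now applies with $s=0$, at every $y_0\in\overline B{}_2^k$. It gives
\[
|r\partial_yZ|_{4,(\rho,y_0)}\le C\rho^\kappa,\qquad 0<\rho\le c,
\]
for some $\kappa>0$. Hence $\partial_ya(r,y_0)$ converges at the rate $r^\kappa$ as $r\to0$. Let $T_z$ be the graph of the limit, where $z=(g(y_0),y_0)$.

As in Step 2 above, $T_z$ is tangent to $V$ up to an error $O(\rho^\kappa)$ at scale $\rho$. The slice $N$ by $z+T_z^\perp$ satisfies the hypotheses of Lemma \ref{slice} with $t_0=-\infty$, after decreasing $c$ so that $\sigma\le1$. So $N$ has a unique tangent cone $\cC_z$. It is regular and has density $\Theta_\cC$. It follows that $V_{z,\rho}\to\cC_z\times T_z$ as $\rho\to0$.

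\emph{Part 2.} Fix $z\in\sing V\cap Q_1$. Rotate so that $T_z=\R^k$, and take $\cC_z$ as the new model cone. The singular set is still a Lipschitz graph, and its density is constant. So for every $\epsilon'>0$, the varifold $V_{z,\lambda}$ satisfies $(H_{\epsilon'})$ for the new model once $\lambda$ is small.

Apply Proposition \ref{persist} and Lemma \ref{coord}, and then one more fixed dilation. We obtain pairs $u_\lambda$ on $D$ with
\begin{equation}\label{small}
F(u_\lambda,0)=0,\qquad\|u_\lambda\|_0\to0\quad\text{as }\lambda\to0 .
\end{equation}
The rescaled singular set is the graph of $a_\lambda(0,\cdot)$. By Proposition \ref{tang}, for each $j$ it is $C^j$ in some neighbourhood of $z$. Since $z$ and $j$ are arbitrary, $g$ is $C^\infty$.

\emph{Part 3.} Now $\vartheta=\frac12$ in (\ref{LS}). By Lemma \ref{slice}, the slices in Part 1 converge to their cones at a power rate, uniformly in the singular point $z'$. The plane $T_{z'}$ is also tangent up to a power error. So, on fixed compact sets away from the axis, $V_{z',\rho}$ is within $C\rho^{\mu_0}$ of $\cC_{z'}\times T_{z'}$ for some $\mu_0>0$. By interpolation this holds in $C^7$, with a smaller $\mu_0$.

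Fix $z$ and form $u_\lambda$ as in Part 2. Choose $\mu\in(0,\min(\mu_0,1))$ so that $\mu,1+\mu\notin\Gamma$ for the model $\cC_z$. On a cylinder, $Z$ is independent of $(r,y)$. Hence $[u_\lambda]\le C\lambda^\mu$. Together with (\ref{small}), this gives $\|u_\lambda\|_X\to0$.

Fix a small $\lambda$, and write $u=u_\lambda$. Define
\[
G:X_0\times\R^k\to Y,\qquad G(\xi,p)=F(u+\xi,p),\qquad \xi(p)=u^p-u .
\]
The map $G$ is analytic near the origin. Its $\xi$-derivative is close to $\bL$ there, so it is bounded below by Proposition \ref{hybrid}. By (\ref{shift}), $G(\xi(p),p)=0$. Also $\|\xi(p)\|_X\le C\|u\|_X$, which is as small as we wish. Lemma \ref{analytic} shows that $p\mapsto\xi(p)\in X_0$ is analytic near $0$.

On $X_0$, the map $(a,w)\mapsto a(0,0)=-\int_0^1a_r(r,0)\,dr$ is bounded and linear. Its value at $\xi(p)$ is $a_\lambda(0,p)-a_\lambda(0,0)$. Thus the singular set is analytic near $z$.
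\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{hyp}}]
Put $k=n-7$. We work locally, so the density of $M$ is bounded. The non-flat $7$-dimensional minimizing cones in $\R^8$ that obey this bound are regular, and they form a compact family. By a finite covering, one $\epsilon$ serves in parts 1 and 2 of Theorem \ref{main} for all of them.

The density is upper semicontinuous, so its restriction to $\mathcal G$ has a dense set of continuity points. Every non-empty open subset of $\mathcal G$ therefore contains a non-empty open set $\mathcal G'$ on which the density oscillates by less than $\epsilon$.

By Rademacher's theorem and the stratification of $\sing M$, almost every $z\in\mathcal G'$ has two properties. First, $\mathcal G$ is differentiable at $z$. Second, $M$ has a tangent cone $\cC\times\R^k$ at $z$, with $\cC$ in our family. The tangent plane of $\mathcal G$ consists of singular points of this cone, so it is the axis.

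Along the sequence defining the tangent cone, the rescalings of $\mathcal G$ are images of maps converging locally uniformly to the inclusion of the axis. By Brouwer's theorem they eventually project onto $\overline B{}_3^k$. So $(H_\epsilon)$ holds, and $\sing M$ is a smooth $k$-manifold near $z$. By invariance of domain, it agrees with $\mathcal G$ near $z$.
\end{proof}

\section{Appendix}

\subsection{Appendix A: Almost minimal slices}

The following is a form of Simon's argument \cite{S83} with an error term.

\begin{lem}\label{slice}
Let $N\subset\R^\ell$ be the submanifold
\[
\Big\{e^t\frac{\theta+h(t,\theta)}{|\theta+h(t,\theta)|}:\ t_0\le t\le t_1,\ \theta\in\Sigma\Big\},
\]
where $h$ is a normal field of small $C^4$ norm. Suppose that $|x|\vec H_N$ and its first two derivatives in $(t,\theta)$ are bounded by $C\tau(t)$, with $\tau$ as in (\ref{tau}) and $0<\sigma\le1$. Let $\Sigma_t=e^{-t}N\cap S^{\ell-1}$, and put $E(t)=\int_{\Sigma_t}|x^T|$, where $x^T$ is the component of the position vector tangent to $e^{-t}N$. Then
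\[
\int_{t_0+1}^{t_1-1}\|\partial_th\|_{L^2(\Sigma)}\,dt\le C\Big(\sup_t\big|E(t)-|\Sigma|\big|+\sigma^2\Big)^\vartheta .
\]
If $t_0=-\infty$, then $\Sigma_t$ converges to a minimal submanifold of volume $|\Sigma|$ as $t\to-\infty$. If moreover $\vartheta=\frac12$, the convergence is exponential in $t$, with uniform constants.
\end{lem}

\begin{proof}
Put $\varphi(t)=\|\partial_th(t)\|_{L^2}$. It is comparable to the $L^2(\Sigma_t)$ norm of the normal component $x^\perp$. Hence $E=|\Sigma_t|+O(\varphi^2)$.

We have $\operatorname{div}_N(|x|^{-m}x)=m|x|^{-m-2}|x^\perp|^2$. The divergence theorem and the coarea formula give
\[
E'\ge c\varphi^2-C\tau\varphi .
\]
Let $t_*$ be the midpoint of $[t_0,t_1]$, or $-\infty$ if $t_0=-\infty$. Then $|\int_{t_*}^t\tau^2|\le C\tau(t)^2$. For a large constant $C_1$, the function
\[
G(t)=E(t)-|\Sigma|+C_1\int_{t_*}^t\tau^2
\]
satisfies $G'\ge c(\varphi^2+\tau^2)$. Define $q(t)=\big(\int_{t-1}^{t+1}\varphi^2\big)^{1/2}+\tau(t)$. It is bounded, and
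\begin{equation}\label{A1}
G(t+1)-G(t-1)\ge c\,q(t)^2 .
\end{equation}

The mean curvature operator is autonomous in $t$. So $\partial_th$ solves a linear elliptic system with right side $O(\tau)$ in $C^1$. Interior estimates bound the $C^2$ norm of $\partial_th$ at time $t$ by $Cq(t)$. It follows that $\varphi\le Cq$ and $|\vec H_{\Sigma_t}|\le Cq$. Inequality (\ref{LS}) now gives
\begin{equation}\label{A2}
|G(t)|^{1-\vartheta}\le Cq(t).
\end{equation}

Let $\Psi(b)=\operatorname{sign}(b)|b|^\vartheta$. By (\ref{A1}), the interval $[G(t-1),G(t+1)]$ contains a subinterval of length $cq^2/2$ with an endpoint at $G(t)$. On it $|b|\le Cq^{1/(1-\vartheta)}$, by (\ref{A2}) and $\vartheta\le\frac12$. So $\Psi'\ge c/q$ there, and
\[
\Psi(G(t+1))-\Psi(G(t-1))\ge c\,q(t).
\]
Integrating in $t$ gives $\int q\le C\sup|G|^\vartheta$. This proves the estimate.

Let $t_0=-\infty$. Then $q$ is integrable, so $h(t)$ converges in $L^2$, and hence in $C^3$. The limit is minimal because $|\vec H_{\Sigma_t}|\le Cq$. It has volume $|\Sigma|$ by (\ref{LS}).

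Also $G(-\infty)=0$ by (\ref{A2}), so $G\ge0$. If $\vartheta=\frac12$, then (\ref{A1}) and (\ref{A2}) give
\[
G(t-1)\le G(t)\le C\big(G(t+1)-G(t-1)\big).
\]
Thus $G$ decays exponentially as $t\to-\infty$. By (\ref{A1}), so does $q$.
\end{proof}

\subsection{Appendix B: Analytic dependence without surjectivity}

\begin{lem}\label{analytic}
Let $X_0,Y$ be Banach spaces. Let $G$ be an analytic map to $Y$ on $\{\|\xi\|<\delta,\ |p|<\delta\}\subset X_0\times\R^k$. Put $\Lambda=D_\xi G(0,0)$. Assume that $\|\Lambda\xi\|\ge c\|\xi\|$, and that $\|D_\xi G-\Lambda\|\le c/2$ on this set. Suppose that for each small $p$ there is $\xi(p)$ with $\|\xi(p)\|<\delta$ and $G(\xi(p),p)=0$, and that $\xi(0)=0$. Then $p\mapsto\xi(p)$ is analytic near $0$.
\end{lem}

\begin{proof}
We have $\|G(\xi,p)-G(\xi',p)\|\ge\frac c2\|\xi-\xi'\|$. Hence $\xi(p)$ is the only zero of $G(\cdot,p)$, and $\xi(p)=O(|p|)$. Write $G=\Lambda\xi-R(\xi,p)$, so that $R$ and $D_\xi R$ vanish at the origin.

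Suppose $\xi(p)=P_{j-1}(p)+O(|p|^j)$, where $P_{j-1}$ is an $X_0$-valued polynomial of degree at most $j-1$. This holds for $j=1$ with $P_0=0$. Then
\[
\Lambda\xi(p)=R(P_{j-1}(p),p)+O(|p|^{j+1}).
\]
Consider the Taylor polynomial of degree $j$ of $R(P_{j-1}(p),p)$. Its terms of degree less than $j$ add up to $\Lambda P_{j-1}$. Its term of degree $j$ is
\[
\lim_{t\to0}t^{-j}\Lambda\big(\xi(tp)-P_{j-1}(tp)\big),
\]
which lies in the closed range of $\Lambda$. So this Taylor polynomial equals $\Lambda P_j$ for an $X_0$-valued polynomial $P_j$ extending $P_{j-1}$. Moreover $\xi(p)=P_j(p)+O(|p|^{j+1})$. This defines $P_j$ for all $j$.

For $t>0$, let $b_j$ be the sum of the norms of the coefficients of $P_j$, each multiplied by $t$ raised to the degree of its monomial. Since $R$ is analytic and its linear part involves only $p$, there is $K$ with
\[
b_j\le Kt+\sum_{i\ge2}K^i(b_{j-1}+t)^i .
\]
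If $t$ is small, induction gives $b_j\le2Kt$ for all $j$. Hence the $P_j$ converge near $0$ to an analytic map $\tilde\xi$. The analytic function $G(\tilde\xi(p),p)$ vanishes to infinite order at $0$, so it is zero. By uniqueness, $\xi=\tilde\xi$ near $0$.
\end{proof}

\section{Index of notation}
\begin{center}
\begin{tabular}{|l|l|}\hline
Notation & Location\\\hline
$\cC$, $\Sigma$, $\Theta_\cC$, integrable link & Definition 2.1\\
$(H_\epsilon)$, $S$, $\eta$-good & Definition 2.2\\
$\HH$, $J$, $\Gamma$, generic weight & Definition 2.3\\
pair, $Z$, box, $\|\cdot\|_\nu$, $D$, $\cK$ & Definition 2.4\\
$\Xi$, $F$, $\bL$, $u^p$ & Section 3.1\\
$X$, $X_0$, $Y$, $[u]$ & Section 3.4\\\hline
\end{tabular}
\end{center}

\begin{thebibliography}{99}\small
\bibitem{AS} D. Adams, L. Simon, Rates of asymptotic convergence near isolated singularities of geometric extrema, Indiana Univ. Math. J. 37 (1988).
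\bibitem{Al} W. Allard, On the first variation of a varifold, Ann. of Math. 95 (1972).
\bibitem{An} S. Angenent, Nonlinear analytic semiflows, Proc. Roy. Soc. Edinburgh Sect. A 115 (1990).
\bibitem{CHS} L. Caffarelli, R. Hardt, L. Simon, Minimal surfaces with isolated singularities, Manuscripta Math. 48 (1984).
\bibitem{CES} M. Colombo, N. Edelen, L. Spolaor, The singular set of minimal surfaces near polyhedral cones, J. Differential Geom. 120 (2022).
\bibitem{KNS} D. Kinderlehrer, L. Nirenberg, J. Spruck, Regularity in elliptic free boundary problems I, J. Analyse Math. 34 (1978).
\bibitem{Kr} B. Krummel, Regularity of minimal hypersurfaces with a common free boundary, Calc. Var. 51 (2014).
\bibitem{LM} R. Lockhart, R. McOwen, Elliptic differential operators on noncompact manifolds, Ann. Scuola Norm. Sup. Pisa 12 (1985).
\bibitem{Ma} R. Mazzeo, Elliptic theory of differential edge operators I, Comm. PDE 16 (1991).
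\bibitem{MP} R. Mazzeo, G. J. Parker, Nonproduct minimal submanifolds with cylindrical tangent cones, arXiv:2610.20862.
\bibitem{NV} A. Naber, D. Valtorta, The singular structure and regularity of stationary varifolds, J. Eur. Math. Soc. 22 (2020).
\bibitem{S83} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, Ann. of Math. 118 (1983).
\bibitem{S83b} L. Simon, Lectures on Geometric Measure Theory, Australian National University, 1983.
\bibitem{S93} L. Simon, Cylindrical tangent cones and the singular set of minimal submanifolds, J. Differential Geom. 38 (1993).
\bibitem{S94} L. Simon, Uniqueness of some cylindrical tangent cones, Comm. Anal. Geom. 2 (1994).
\bibitem{S95} L. Simon, Rectifiability of the singular sets of multiplicity 1 minimal surfaces and energy minimizing maps, Surveys in Differential Geometry II (1995).
\bibitem{S96} L. Simon, Theorems on Regularity and Singularity of Energy Minimizing Maps, Birkh\"auser, 1996.
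\bibitem{S97} L. Simon, Schauder estimates by scaling, Calc. Var. 5 (1997).
\bibitem{S23} L. Simon, Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$, Ann. of Math. 197 (2023).
\bibitem{SWX} A. Sun, Z. Wang, J. Xue, Regularity of cylindrical singular sets of mean curvature flow, arXiv:2509.01707.
\bibitem{Sz1} G. Sz\'ekelyhidi, Uniqueness of certain cylindrical tangent cones, arXiv:2012.02065.
\bibitem{Sz2} G. Sz\'ekelyhidi, Minimal hypersurfaces with cylindrical tangent cones, arXiv:2107.14786.
\bibitem{VG} A. Vanderbauwhede, S. van Gils, Center manifolds and contractions on a scale of Banach spaces, J. Funct. Anal. 72 (1987).
\bibitem{W} Y. Wang, Deformation of singular connections I: $G_2$-instantons with point singularities, arXiv preprint (2016).
\bibitem{SL} Regularity of exact special Lagrangians near stable cylindrical cones, arXiv:2612.10329.
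\end{thebibliography}
\end{document}
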